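\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\arcsinh}{arcsinh}
\DeclareMathOperator{\re}{Re}

\begin{document}
\sloppy

\begin{center}
{\large\bf Topological recursion for the covers of a hyperbolic surface}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
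\end{center}

\begin{abstract}
Fix any lattice $\Gamma\subset PSL_2(\R)$, and count the covers of $\Gamma\backslash\HH$ of genus $g$ with $n$ funnels by their boundary lengths. This gives a sequence of Dirichlet series, the first of which is expressed by Selberg's zeta function. We prove that they continue meromorphically past the origin, and that their polar parts there obey the topological recursion of the Weil--Petersson curve. Mirzakhani's recursion thus holds inside each single hyperbolic surface. A consequence is a prime geodesic theorem in every genus, with the whole main term given by the recursion and an exponentially smaller error. For the modular group, the objects counted are triangulated surfaces.
\end{abstract}

\section{Introduction}

Let $\Gamma$ be a lattice in $G=PSL_2(\R)$, possibly with cusps and torsion, and put
\begin{equation}
\Sigma=\Gamma\backslash\HH,\qquad \hbar=\frac1{2\pi\area(\Sigma)},\qquad \sigma(x)=2\sinh\frac x2 .
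\end{equation}
Let $H\ne1$ be a finitely generated subgroup of infinite index whose non-trivial elements are all hyperbolic. The cover $H\backslash\HH$ of $\Sigma$ is a surface of some genus $g$ with $n\ge1$ funnels, cut off by closed geodesics of lengths $L_1,\dots,L_n$. Its convex core is compact and is immersed in $\Sigma$ with geodesic boundary. Let $\mathcal C_{g,n}$ be the set of isomorphism classes of such covers, with numbered funnels. We define
\begin{equation}\label{defW}
W_{g,n}(z_1,\dots,z_n)=\sum_{\mathcal C_{g,n}}\frac1{\#\Aut}\prod_{i=1}^n\frac{L_i\,e^{-z_iL_i}}{\sigma(L_i)},\qquad W_{0,1}=0,
\end{equation}
where $\Aut$ is the group of deck transformations preserving each funnel.

Covers of type $(0,2)$ correspond to closed geodesics. Let $\mathcal Z(s)=\prod_{\gamma}\prod_{m\ge0}(1-e^{-(s+m)\ell(\gamma)})$ be Selberg's zeta function, a product over primitive hyperbolic conjugacy classes. Expanding its logarithm gives
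\begin{equation}\label{W02}
W_{0,2}(z_1,z_2)=-\sum_{k\ge1}(\log\mathcal Z)''(z_1+z_2+k)=\frac1{(z_1+z_2)^2}+\phi(z_1+z_2),
\end{equation}
where $\phi$ is holomorphic near $0$. We set $c_\Gamma=\phi(0)$.

Mirzakhani \cite{Mi1,Mi2} computed the Weil--Petersson volumes $V_{g,n}(L)$ by a recursion, whose Laplace transform is the topological recursion of the curve $x=z^2$, $y\propto\sin2\pi z$ \cite{EO}. Eynard \cite{Ey} derived it from ribbon graphs, extended it to all $\kappa$ classes, and asked how these volumes are related to the enumeration of discrete surfaces. We show that the discrete sums \eqref{defW} satisfy the recursion of the same curve, with no scaling limit and no average over $\Sigma$.

\begin{theorem}\label{main}
Let $\Gamma$ be any lattice in $PSL_2(\R)$.

(a) If $2g-2+n>0$, the series $W_{g,n}$ converges for $\re z_i>0$. It continues meromorphically to $\re z_i>-\varepsilon$, for some $\varepsilon=\varepsilon(\Gamma,g,n)>0$. Its only poles there are the hyperplanes $z_i=0$, and its principal part in each variable is even.

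(b) Let $n\ge0$, $2g-1+n>0$ and $K=\{z_1,\dots,z_n\}$. The principal part of $W_{g,n+1}(z_0,K)$ at $z_0=0$ equals
\begin{multline}\label{rec}
\Res_{z\to0}\frac{\pi\hbar\;dz}{(z_0^2-z^2)\sin2\pi z}\Big[W_{g-1,n+2}(z,z,K)\\
+\sum_{h=0}^g\sum_{J\subset K}W_{h,1+|J|}(z,J)\,W_{g-h,1+n-|J|}(z,K\setminus J)\Big].
\end{multline}
\end{theorem}

The recursion gives every part of $W_{g,n}$ which is polar in at least one variable. It does not give the part which is regular in all variables, so it is a blobbed topological recursion in the sense of Borot and Shadrin \cite{BS}. The counting asymptotics are governed by the part which is polar in all variables. By (a), this part can be written as
\[
\hbar^{2g-2+n}\int_{\R_+^n}P_{g,n}(L)\prod_iL_ie^{-z_iL_i}dL_i
\]
for a polynomial $P_{g,n}$ in $L_1^2,\dots,L_n^2$.

\begin{corollary}\label{cor}
For $2g-2+n>0$ there are $c,N>0$ such that, for $\Lambda_i\ge1$ and $|\Lambda|=\sum_i\Lambda_i$,
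\begin{equation}\label{count}
\sum_{\mathcal C_{g,n},\ L_i\le\Lambda_i}\frac1{\#\Aut}
=\hbar^{2g-2+n}\int_{0\le L_i\le\Lambda_i}P_{g,n}(L)\prod_ie^{L_i/2}dL_i+O\big(|\Lambda|^Ne^{|\Lambda|/2-c\min\Lambda_i}\big).
\end{equation}
Moreover, if $\delta$ is the total boundary class,
\begin{equation}\label{top}
P_{g,n}(L)=\int_{\overline\M_{g,n}}\big(1+2\pi^2\kappa_1+c_\Gamma\,\delta\big)\,e^{\frac12\sum L_i^2\psi_i}+\big(\text{terms of degree}\le6g-10+2n\big).
\end{equation}
\end{corollary}

The closest earlier results give first order asymptotics. Bowen counted immersed pairs of pants \cite{Bo1}. He also extended the prime geodesic theorem to free subgroups, with a volume form on the character variety as main term \cite{Bo2}. For closed $\Sigma$, Erlandsson and Souto \cite{ES} found the leading term, of order $\Lambda^{6g-4}e^{\Lambda/2}$, for the number of geodesics which bound an immersed surface of genus $g$. Analogues for word metrics are studied in \cite{Pa,CCN}. To our knowledge, the published work contains neither the lower terms in general topology nor a recursion between different topologies.

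\medskip
The proof has four steps.
\begin{itemize}
\item We view the covers as an atomic measure $\mu$ on Teichm\"uller space, and bound its growth by means of ribbon graphs.
\item For a large parameter $T$, each hyperbolic surface has a largest ``small'' subsurface, with boundary length $O(T)$. We define a measure $\mu^T$ which is atomic on this subsurface and is the Weil--Petersson measure on the rest.
\item Inclusion--exclusion and Mirzakhani's form of the McShane identity show that $\mu^T$ satisfies \eqref{rec} exactly, for every $T$.
\item Mixing of the geodesic flow, applied to one pair of pants at a time, shows that $\mu^T$ is exponentially close to $\mu$. This lets us send $T$ to infinity in a neighbourhood of $z=0$.
\end{itemize}
The use of mixing to count pants comes from \cite{Bo1,KM}. The truncation is modelled on the Harder--Narasimhan filtration. The annular terms of our inclusion--exclusion have the form of the multicurve statistics of Andersen, Borot and Orantin \cite{ABO}.

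\medskip
After the proof we consider two specialisations.

$\bullet$ For a closed surface, the constant of \cite{ES} appears as a Witten--Kontsevich intersection number.

$\bullet$ For $\Gamma=PSL_2(\mathbb Z)$, the theorem becomes a statement about triangulated surfaces, weighted by the degrees of their vertices.

\section{Proof of the theorem}

The letters $C,c,N$ denote positive constants which may change from line to line. They depend only on $\Gamma$ and on the topology, and never on $T$. We always take $R\ge1$. Translation lengths of hyperbolic elements of $\Gamma$ are bounded below, and we use this without further mention.

\subsection{Measures on Teichm\"uller space}

A \emph{surface} $S$ is compact and oriented. It may be empty or disconnected, and each component has non-empty boundary and $\chi\le0$. For connected $S$, let $\T(S)$ be the space of marked hyperbolic structures with geodesic boundaries of arbitrary positive lengths. For an annulus this is $\R_+$, the length of its closed geodesic. Let $\Mod(S)$ be the group of mapping classes preserving each boundary curve. Integrals over $\M(S)=\T(S)/\Mod(S)$ are taken in the orbifold sense. We write $|X|$ for the total boundary length of $X\in\T(S)$.

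Let $\mathcal R(S)$ be the set of $\Gamma$-conjugacy classes of homomorphisms $\rho:\pi_1S\to\Gamma$ which are the holonomy of a point $X_\rho\in\T(S)$. Put
\[
w(\rho)=\prod_i\frac1{\sigma(L_i)}\quad\text{if }\chi(S)<0,\qquad w(\rho)=\frac{\ell_0}{\sigma(\ell)^2}\quad\text{for an annulus}.
\]
Here $\ell_0$ is the translation length of a generator of the centraliser of $\rho$ in $\Gamma$. Let $\mu_S$ be the sum of the point masses $w(\rho)$ placed at $X_\rho$. For disconnected $S$, all these objects are products over the components. If $S$ has type $(g,n)$, then $\mathcal R(S)/\Mod(S)=\mathcal C_{g,n}$, and
\begin{equation}\label{Wmu}
W_{g,n}=\int_{\M(S)}\prod_iL_ie^{-z_iL_i}\,d\mu_S\quad(\chi<0),\qquad W_{0,2}=\int\ell\,e^{-(z_1+z_2)\ell}\,d\mu_S .
\end{equation}

\begin{definition}
A $\pi_1$-injective subsurface $Y$ of the interior of $S$, taken up to isotopy, is \emph{admissible} if each component of $S\setminus Y$ meets $\partial S$. We then write $Y\le S$. The restriction of $X\in\T(S)$ to $Y$ is denoted by $X_Y$.
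\end{definition}

Both $\emptyset$ and $S$ are admissible. If $Z\le S$, the admissible subsurfaces of $Z$ are exactly those of $S$ which are contained in $Z$.

For $Y\le S$, choose a pants decomposition of $S$ containing $\partial Y$. The Fenchel--Nielsen coordinates of $S$, boundary lengths included, consist of those of $Y$ and of some others, say $y$. We extend a measure $m$ on $\T(Y)$ to $\T(S)$ by
\begin{equation}
E_Y^S\,m=\hbar^{\chi(Y)-\chi(S)}\;m\otimes dy .
\end{equation}
By Wolpert's formula \cite{Wo}, the Weil--Petersson volume at fixed boundary lengths is Lebesgue measure in any Fenchel--Nielsen coordinates. Hence $E_Y^S$ does not depend on the choices, and $E_Z^SE_Y^Z=E_Y^S$.

A \emph{move} $S\to S'$ is one of the following operations:
\begin{itemize}
\item type 0: delete an annular component;
\item type 1: cut a component with $\chi<0$ along an essential simple arc with both ends on the same boundary curve;
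\item type 2: the same, for an arc with its ends on two different boundary curves.
\end{itemize}
Then $S'\le S$. In types 1 and 2, $S$ is the union of $S'$ and a pair of pants containing the arc. Each move lowers $2|\chi|$ plus the number of components, so sequences of moves have bounded length.

\subsection{An upper bound from ribbon graphs}

An \emph{arc} of $X$ is a geodesic segment orthogonal to $\partial X$ at both ends. We use the same letter for a curve or arc and for its length.

Let $X$ be connected with $\chi<0$. The cut locus of $\partial X$ is a ribbon graph with at most $3|\chi|$ edges, onto which $X$ retracts \cite{BE}. Each edge $e$ lies on the perpendicular bisector of an arc $a_e$, and projects onto two boundary segments of equal length $t_e$. Comparing with the projection of the whole bisector, we get
\begin{equation}\label{spine}
|X|=2\sum_et_e,\qquad t_e\le2\arcsinh\frac1{\sinh(a_e/2)} .
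\end{equation}

Fix disjoint horoball neighbourhoods of the cusps of $\Sigma$. The \emph{depth} of a point is its distance to their complement. Let $\dep(\rho)$ be the largest depth in the image of $X_\rho$. It cannot increase when $\rho$ is restricted to a subsurface.

\begin{lemma}\label{apriori}
The sum of $w(\rho)e^{\dep(\rho)/2}$ over the $\rho\in\mathcal R(S)/\Mod(S)$ with $|X_\rho|\le R$ is at most $CR^N$.
\end{lemma}

\begin{proof}
We may assume that $S$ is connected. It suffices to bound $\sum e^{-|X|/2+\dep/2}$ over conjugacy classes of subgroups $H$. Fix $o\in\HH$. By volume comparison,
\begin{equation}\label{orbit}
\sum_{\gamma\in\Gamma,\ d(o,\gamma o)\le R}e^{-d(o,\gamma o)}\le CR .
\end{equation}

Suppose first that $\Gamma$ is cocompact. Cyclic $H$ are covered by \eqref{orbit}. Otherwise the area of $X$ is fixed and its systole is bounded below, so every point of $X$ is within distance $C$ of $\partial X$. Thus the edge $e$ has length at most $t_e+C$. Lift the image of each vertex to a fixed compact fundamental domain. The edges are then labelled by elements $\gamma_e\in\Gamma$ with $d(o,\gamma_eo)\le t_e+C$, and the labelled graph determines $H$. The bound follows from \eqref{spine} and \eqref{orbit}.

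Suppose now that $\Gamma$ has cusps. Fix a $\Gamma$-invariant tessellation of $\HH$ by ideal polygons with vertices at the cusps \cite{EP}, and choose centres of the tiles equivariantly. The dual graph is a tree. For a reduced path $m$ in this tree, let $d(m)$ be the hyperbolic distance between its ends. Call $m$ a \emph{fan} if all the sides it crosses share an ideal vertex. Call an edge of $m$ a \emph{switch} if the sides crossed just before and just after it share no vertex. A path without switches is a fan. Since there are finitely many tiles modulo $\Gamma$, two facts hold:
\begin{itemize}
\item a fan with $k$ edges has $d=2\log k+O(1)$, and there are $O(1)$ such fans modulo $\Gamma$;
\item a geodesic which crosses the same sides as a path passes within distance $O(1)$ of each switch of the path.
\end{itemize}
So lengths add, up to $O(1)$, when a path is cut at a switch. Also, a closed geodesic whose longest fan has $k$ edges has depth at most $\log k+O(1)$.

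The quotient by $H$ of the smallest $H$-invariant subtree is a finite ribbon graph, and the boundary geodesics of $X$ follow its faces. Cut this graph at its vertices of valence at least $3$. Then cut each resulting chain at its first and last switch. We obtain $O(1)$ pieces of two kinds: fans with $k_1,k_2,\dots$ edges, and middle pieces $m$ which begin and end at switches. If $H$ is cyclic, we instead cut the circle at one switch and obtain a single middle piece. Let $k_*=\max(1,k_1,k_2,\dots)$, and let $k(m)$ be the number of edges of the longest fan in $m$.

Each piece is followed by the faces twice, and outside the middle pieces the faces have $O(1)$ switches. Consider a fan piece with at least two edges, and the face on the side opposite to its ideal vertex. This face has a switch at both ends of the piece, because at a vertex of valence at least $3$ it takes the branch farthest from the ideal vertex. So this side contributes $2\log k_j+O(1)$ to $|X|$ by itself. The other side of the longest fan piece contributes at least a further $2\log k_*-C$. Therefore
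\[
\tfrac12|X|\ge\sum_md(m)+\sum_j\log k_j+\log k_*-C,\qquad e^{\dep}\le C\,k_*\prod_mk(m).
\]
The $\Gamma$-orbits of the pieces determine $H$ up to $O(1)$ choices. The sum of $k_*^{-1/2}\prod_jk_j^{-1}$ over the $k_j$ converges. For a middle piece, cut out its longest fan and apply \eqref{orbit} to the two remaining paths. This gives
\[
\sum_{d(m)\le R+C}e^{-d(m)}k(m)^{1/2}\le CR^2\sum_kk^{-3/2},
\]
and the lemma follows.
\end{proof}

In particular, $W_{g,n}$ converges for $\re z_i>0$.

\subsection{The truncated measure}

Let $T$ be a sufficiently large integer.

\begin{definition}
An arc $a$ is \emph{narrow} if $\sinh a\,\sinh(T/2)\le1$. A move is \emph{legal} for $X$ if it cuts a narrow arc or deletes an annulus of length at least $T$. We call $X$ \emph{small} if it has no legal move.
\end{definition}

We apply the collar theorem \cite[Ch.~4]{Bu} to the double of $X$. It shows that narrow arcs are simple and pairwise disjoint, so that there are at most $3|\chi|$ of them. It also shows that a closed geodesic meeting a narrow arc $a$ has length at least
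\begin{equation}\label{collar}
2\arcsinh(1/\sinh a)\ge T .
\end{equation}
This includes the boundary curves at the ends of $a$.

\begin{lemma}\label{core}
If $X$ is small, then $|X|\le CT$. For any $X\in\T(S)$, the set of $Y\le S$ with $X_Y$ small is finite and has a greatest element $Y(X)$. If $S\to S'$ is legal for $X$, then $Y(X)=Y(X_{S'})$.
\end{lemma}

\begin{proof}
The first statement follows from \eqref{spine}. It implies finiteness, because $X$ has finitely many closed geodesics of bounded length.

Let $X_Y$ be small, and let $a$ be a narrow arc of $X$. By \eqref{collar}, $a$ misses the geodesics of the annular components of $Y$. If it met another component of $X_Y$, a segment of $a$ would join two boundary points of that component. The arc homotopic to this segment would be narrow, which is excluded. So $Y$ is disjoint from $a$. Nor can $Y$ contain an annular component of $S$ of length at least $T$. Hence $Y\le S'$ for every legal move. Performing legal moves until none is left, we reach a small subsurface which contains all the others.
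\end{proof}

\begin{definition}
The \emph{truncated measure} is
\begin{equation}\label{muT}
\mu_S^T=\sum_{Y\le S}\one\big(Y(X)=Y\big)\,E_Y^S\mu_Y .
\end{equation}
We define $W_{g,n}^T$ by \eqref{Wmu}, with $\mu^T$ in place of $\mu$.
\end{definition}

This measure is invariant under $\Mod(S)$ and is a product over the components of $S$. For an annulus it equals $\mu$ on $\ell<T$ and $d\ell$ on $\ell\ge T$.

\begin{lemma}\label{expansion}
There are signed measures $\nu_Z$ on $\T(Z)$, depending on $T$ and invariant under orientation-preserving homeomorphisms, such that
\begin{equation}\label{exp}
\mu_S^T=\sum_{Z\le S}E_Z^S\nu_Z .
\end{equation}
The measure $\nu_Z$ is supported in $|X|\le CT$, and $|\nu_Z|$ has finite mass on $\M(Z)$.
\end{lemma}

\begin{proof}
For each $X$ and $Y$,
\[
\one\big(Y(X)=Y\big)=\sum_{k\ge0}\ \sum_{Y=Z_0<\dots<Z_k\le S}(-1)^k\prod_{j=0}^k\one(X_{Z_j}\text{ small}).
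\]
Indeed, if $X_Y$ is small and $Y\ne Y(X)$, adding or removing $Y(X)$ at the top of the chain cancels the terms in pairs. The other cases are immediate. So \eqref{exp} holds with
\[
\nu_Z=\sum_{k\ge0}\ \sum_{Z_0<\dots<Z_k=Z}(-1)^k\prod_{j=0}^k\one(X_{Z_j}\text{ small})\;E_{Z_0}^Z\mu_{Z_0}.
\]
The chains form finitely many orbits under $\Mod(Z)$. Unfold the sum over one orbit, as in \cite{Mi1}. All the curves $\partial Z_j$ have length at most $CT$. So the mass is finite, by Lemma \ref{apriori} and the finiteness of Weil--Petersson volumes.
\end{proof}

For example, $\nu_\emptyset=1$, and for an annulus $\nu=(\mu-d\ell)\one(\ell<T)$.

Call a boundary curve of $S$ \emph{bound} for $Z$ if it is isotopic to a curve of $\partial Z$, and \emph{free} otherwise. Let $S$ have type $(g,n)$ with $\chi<0$, and unfold \eqref{exp} over the finitely many orbits of $Z$. The twist about a non-peripheral curve of $\partial Z$ integrates to the length of that curve. Each component of $S\setminus Z$ with $\chi<0$ integrates to a volume
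\begin{equation}\label{vol}
V_{h,k}(\ell)=\int_{\overline\M_{h,k}}e^{2\pi^2\kappa_1+\frac12\sum\ell_i^2\psi_i},
\end{equation}
which is a polynomial in the $\ell_i^2$ \cite{Mi2}. Group the terms according to the set $I$ of free curves. The image of $\mu_S^T$ under the map $L:\M(S)\to\R_+^n$ is then
\begin{equation}\label{shape}
\sum_{I\subset\{1,\dots,n\}}\ \sum_{\mathbf d}\ \prod_{i\in I}L_i^{2d_i}dL_i\ \otimes\ \tau^T_{I,\mathbf d},\qquad\sum_{i\in I}d_i\le3g-3+n .
\end{equation}
Here $\tau^T_{I,\mathbf d}$ is a finite signed measure in the variables $L_j$, $j\notin I$, supported in $L_j\le CT$. It is a number when all curves are free. Consequently
\begin{equation}\label{shapeW}
W^T_{g,n}=\sum_{I,\mathbf d}\ \prod_{i\in I}\frac{(2d_i+1)!}{z_i^{2d_i+2}}\ \int\prod_{j\notin I}L_je^{-z_jL_j}\,d\tau^T_{I,\mathbf d},
\end{equation}
and the integrals are entire functions.

\subsection{The recursion for the truncated measure}

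\begin{proposition}\label{exact}
For each $T$, the functions $W^T_{g,n}$ satisfy statement (b) of Theorem \ref{main}.
\end{proposition}

\begin{proof}
Put
\[
D(L,x)=2\log\frac{e^{L/2}+e^{x/2}}{e^{-L/2}+e^{x/2}}>0 .
\]
Let $V$ be a connected hyperbolic surface with $\chi<0$, with a boundary curve $\partial_0$ of length $L_0$. A move of type 1 at $\partial_0$ removes a pair of pants bounded by $\partial_0$ and two other curves $\alpha,\beta$. Mirzakhani's identity \cite{Mi1} can be written
\begin{equation}\label{mcshane}
L_0=\sum_{\text{moves of type 1 at }\partial_0}\big\langle D(L_0,\pm\alpha\pm\beta)\big\rangle .
\end{equation}
Here a curve which is peripheral in $V$ takes both signs, any other curve takes the sign $+$, and the brackets denote the mean. Indeed, Mirzakhani's gap functions are $\mathcal D(L,\alpha,\beta)=D(L,\alpha+\beta)$ and $\mathcal R(L,\alpha,\beta)=\frac12\sum_\pm D(L,\beta\pm\alpha)$. When $V$ is itself a pair of pants, \eqref{mcshane} follows from $D(L,x)+D(L,-x)=2L$.

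We have $\partial_LD=\sum_\pm(1+e^{(x\pm L)/2})^{-1}$, and $\int_\R e^{zx}(1+e^{x/2})^{-1}dx=2\pi/\sin2\pi z$ for $0<\re z<\frac12$. Fourier inversion gives
\begin{equation}\label{fourier}
D(L,x)=\frac1{2\pi i}\int_{\re z=1/4}\frac{4\pi\sinh zL}{z\sin2\pi z}\,e^{-zx}\,dz .
\end{equation}

Let $S$ have type $(g,n+1)$, with boundary curves $\partial_0,\dots,\partial_n$. It suffices to treat $\re z_0,\dots,\re z_n>1$. By \eqref{shapeW}, the principal part of $W^T_{g,n+1}$ at $z_0=0$ is the contribution of those $Z$ in \eqref{exp} for which $\partial_0$ is free. For such a $Z$, the component $V$ of $S\setminus Z$ containing $\partial_0$ has $\chi<0$. We expand the factor $L_0$ of \eqref{Wmu} by the identity \eqref{mcshane} \emph{for $V$}.

The moves of $V$ at $\partial_0$ are the moves $S\to S'$ at $\partial_0$ such that $Z\le S'$. Conversely, if $Z\le S'$ for such a move, then $\partial_0$ is free for $Z$. We can therefore sum first over the move and then over all $Z\le S'$. The exchange is justified because $D>0$ and $|\nu_Z|$ has finite mass. The curve $\alpha$ is peripheral in $V$ exactly when it is bound for $Z$ in $S'$ or is isotopic to one of $\partial_1,\dots,\partial_n$. Put $e_\alpha(z)=\cosh z\alpha$ in this case and $e_\alpha(z)=e^{-z\alpha}$ otherwise. Define $e_\beta$ in the same way.

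Now order $\alpha$ and $\beta$, which gives a factor $\frac12$, and unfold. The $\Mod(S)$-orbits of ordered moves correspond to the terms of the bracket in \eqref{rec}, with annular components of $S'$ corresponding to $W_{0,2}$. The operator $E_{S'}^S$ supplies $\hbar\,dL_0$ and the twists about the new curves. These twists integrate to the length factors required by \eqref{Wmu} for $S'$. Insert \eqref{fourier}, and use $\int_0^\infty e^{-z_0L}\sinh(zL)\,dL=z/(z_0^2-z^2)$. The principal part becomes
\begin{equation}\label{line}
\frac1{2\pi i}\int_{\re z=1/4}\frac{2\pi\hbar\;\Phi(z)\,dz}{(z_0^2-z^2)\sin2\pi z}.
\end{equation}
Here $\Phi$ is the bracket of \eqref{rec} for $W^T$, expanded by \eqref{exp} on $S'$, with $e^{-z\alpha-z\beta}$ replaced by $e_\alpha(z)e_\beta(z)$.

By \eqref{vol}, a non-peripheral length is integrated over $\R_+$ against an odd polynomial. This produces a polynomial in $z^{-2}$. A peripheral length is either bounded by $CT$ or damped by some $e^{-z_jL_j}$. It produces an even function which is holomorphic and bounded in $|\re z|\le\frac14$. So $\Phi$ is even, its only pole in this strip is $z=0$, and the integrand of \eqref{line} is odd and decays exponentially. The integrals over the lines $\re z=\pm\frac14$ are therefore opposite. Hence \eqref{line} is half the residue at $0$, that is,
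\[
\Res_{z\to0}\frac{\pi\hbar\;\Phi(z)\,dz}{(z_0^2-z^2)\sin2\pi z}.
\]
Finally, write $e^{-z\alpha}=\cosh z\alpha-\sinh z\alpha$ for each peripheral curve. The true bracket differs from $\Phi$ by terms with one $\sinh$, which are odd, and by terms with two, which are $O(z^2)$. The kernel is odd and has a simple pole, so none of these terms contributes to the residue.
\end{proof}

\subsection{Attaching one pair of pants}

We use two standard facts about lattices. The first is the prime geodesic theorem with error term \cite[Ch.~10]{Iw}: the sum of $\ell_0$ over hyperbolic conjugacy classes of length at most $x$ is $e^x+O(e^{(1-\eta)x})$, for some $\eta>0$. For an annulus it gives
\begin{equation}\label{pgt}
\mu([x,x'])=x'-x+O(e^{-\eta x})\qquad(0\le x\le x').
\end{equation}
The second is exponential mixing \cite{Ra}: correlations of smooth functions on $\Gamma\backslash G$ under the geodesic flow decay exponentially, with a constant bounded by the product of fixed $L^2$ Sobolev norms.

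Put
\[
M(u,v,r)=\begin{pmatrix}e^{u/2}&0\\0&e^{-u/2}\end{pmatrix}\begin{pmatrix}\cosh\frac r2&\sinh\frac r2\\ \sinh\frac r2&\cosh\frac r2\end{pmatrix}\begin{pmatrix}e^{v/2}&0\\0&e^{-v/2}\end{pmatrix},\qquad r>0 .
\]
Let $\tilde\alpha,\tilde\beta$ be geodesic lines, each with a chosen outer side. Consider the isometries which carry $\tilde\beta$ to a line at positive distance from $\tilde\alpha$, with the outer sides facing each other. For suitable $A_1,A_2\in G$, they are exactly the elements $A_1M(u,v,r)A_2$. Here $r$ is the length of the common perpendicular, and $u,v$ are the positions of its feet on $\tilde\alpha,\tilde\beta$. In these coordinates the Liouville measure is $\sinh r\,du\,dv\,dr$. Its total mass on $\Gamma\backslash G$ is $2\pi\area(\Sigma)=1/\hbar$.

The next lemma is the usual thickening argument (compare \cite{KM}). We include it because we need uniformity in the two lines.

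\begin{lemma}\label{mix}
If $\eta\in(0,\frac12)$ is small enough, the following holds for large $t$. Let $Q\subset\R^2\times[t,\infty)$ be a cube of side $\xi=e^{-\eta t}$ whose feet have depth at most $\eta t$. Then, uniformly in $A_1,A_2$,
\[
\#\{(u,v,r)\in Q:\ A_1M(u,v,r)A_2\in\Gamma\}=(1+O(\xi))\,\hbar\int_Q\sinh r\,du\,dv\,dr .
\]
\end{lemma}

\begin{proof}
Changing $A_1$ and $A_2$, we may assume $0\le u,v\le\xi$. The entries $M_{ij}$ are then positive and comparable, and
\[
e^{2u}=\frac{M_{11}M_{12}}{M_{21}M_{22}},\qquad e^{2v}=\frac{M_{11}M_{21}}{M_{12}M_{22}},\qquad\cosh^2\frac r2=M_{11}M_{22}.
\]
Let $U$ be the ball of radius $\xi^2$ about $1\in G$. By these formulas, multiplying $M$ on both sides by elements of $U$ changes $u,v,r$ by $O(\xi^2)$.

The injectivity radius of $\Gamma\backslash G$ at the feet is at least $c\xi$. So there are smooth probability densities $\varphi_1,\varphi_2$, supported in $\Gamma A_1U$ and $\Gamma A_2^{-1}U$, with Sobolev norms $O(\xi^{-N})$. Let $Q^\pm$ be $Q$ enlarged or shrunk by $C\xi^2$. By unfolding, the number we seek lies between the integrals of $\int\varphi_1(x)\varphi_2(xM)\,dx$ over $M(Q^-)$ and $M(Q^+)$. By mixing, this correlation is $\hbar+O(\xi^{-2N}e^{-ct})$. That is $\hbar+O(\xi)$ when $\eta$ is small.
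\end{proof}

We fix such an $\eta$, small enough for \eqref{pgt} as well, and put $\theta=\eta T/2$.

Call a family of functions \emph{tame} if it is defined, together with its real parameters, by one first order formula in $(\R,+,\cdot,<,\exp)$. By Wilkie's theorem \cite{Wi}, this structure is o-minimal. We need two consequences for a tame family with $|f|\le1$, with constants depending only on the family. In one variable, $f$ has bounded variation. In three variables, cut a cube of side $R$ into cubes $Q$ of side $\xi$. The boundary of each set $\{f>s\}$ has dimension at most $2$, and so meets at most $C(R/\xi)^2$ of these cubes \cite[Ch.~5]{YC}. Integrating over $s$ gives
\begin{equation}\label{osc}
\sum_Q\big(\sup_Qf-\inf_Qf\big)\le C(R/\xi)^2 .
\end{equation}

We now describe the pair of pants of a move $S\to S'$, using the formulas for right-angled polygons \cite[Ch.~2]{Bu}. In type 1 it is bounded by $L\subset\partial S$ and $\alpha,\beta\subset\partial S'$. Let $r$ be its seam from $\alpha$ to $\beta$. Then
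\begin{equation}\label{type1}
\cosh\frac L2=\sinh\frac\alpha2\sinh\frac\beta2\cosh r-\cosh\frac\alpha2\cosh\frac\beta2,\qquad J:=\frac{\partial L}{\partial r}=\frac{\sigma(\alpha)\sigma(\beta)}{\sigma(L)}\sinh r .
\end{equation}
In type 2 it is bounded by $L_1,L_2\subset\partial S$ and $\alpha\subset\partial S'$. Let $r$ be its simple arc from $\alpha$ to $\alpha$. The feet of this arc divide $\alpha$ into segments $x_1+x_2=\alpha$, and
\begin{equation}\label{type2}
\cosh\frac{L_i}2=\sinh\frac r2\sinh\frac{x_i}2,\qquad J:=\Big|\frac{\partial(L_1,L_2)}{\partial(r,x_1)}\Big|=\frac{\sigma(\alpha)}{\sigma(L_1)\sigma(L_2)}\sinh r .
\end{equation}

\begin{definition}
A move is \emph{long} for $X$ if the following holds. In type 0, the deleted annulus has length at least $\theta$. In type 1, $r\ge\theta$. In type 2, $r\ge T$ and $x_1,x_2\ge e^{-\theta}$.
\end{definition}

\begin{lemma}\label{legal}
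A legal move is either long or the composite of two long moves with the same pair of pants.
\end{lemma}

\begin{proof}
This is clear in type 0. In the other types, let $a$ be the arc which is cut. The arcs $a$ and $r$ cross orthogonally, and together with the seams they cut the pants into four right-angled pentagons. In such a pentagon, the hyperbolic sines of two adjacent sides have product greater than $1$. Since $a$ is narrow, each of the two parts of $r$ is at least $T/2$. So $r\ge T$.

It remains to consider type 2 with some $x_i<e^{-\theta}$. The seam $s$ from $\alpha$ to $L_i$ is adjacent to the side $x_i/2$. Hence $\sinh s>1/\sinh(x_i/2)$, and $s\ge\theta$. Also $L_i\ge T$, by \eqref{collar}. Let $S''$ be the disjoint union of $S'$ and an annulus parallel to $L_i$. Then $S\to S''$ is long of type 1, and $S''\to S'$ is long of type 0.
\end{proof}

\begin{lemma}\label{step}
Let $S\to S'$ be a move, and let $\rho'\in\mathcal R(S')$ satisfy $\dep(\rho')\le\eta\theta$ and $|X_{\rho'}|\le R$. Let $y$ be the Fenchel--Nielsen coordinates of $S$ which are not coordinates of $S'$. Let $f(y)$ belong to a tame family with $|f|\le1$. Assume that $f$ vanishes unless the move is long, $|X|\le R$, and each twist in $y$ lies between $0$ and the length of its curve. Then
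\[
\Big|\sum_{\rho|_{S'}=\rho'}w(\rho)f(y(\rho))-w(\rho')\,\hbar^{\chi(S')-\chi(S)}\int f\,dy\Big|\le C\,w(\rho')\,R^3e^{-\eta\theta}.
\]
\end{lemma}

\begin{proof}
Type 0 follows from \eqref{pgt} and bounded variation.

For types 1 and 2, suppose first that the pants is not adjacent to an annular component of $S'$. Fix a representative of $\rho'$. An extension of $\rho'$ to $\pi_1S$ with values in $G$ is given by one element $\gamma\in G$. If the cut arc does not separate, $\gamma$ is the image of the new free generator. If it separates, $\gamma$ conjugates the second free factor. The extension has values in $\Gamma$ exactly when $\gamma\in\Gamma$. Different $\gamma$ give non-conjugate extensions, because centralisers are trivial.

The extensions which are holonomies come from gluing a hyperbolic pair of pants to $X_{\rho'}$. For these, $\gamma=A_1M(u,v,r)A_2$, where $\tilde\alpha,\tilde\beta$ are lifts of the boundary curves at the two ends of the arc $r$. Every $(u,v,r)$ for which \eqref{type1} or \eqref{type2} defines positive lengths occurs in this way. In type 1 the twists are $u$ and $v$, up to sign and translation. In type 2, $x_1=\pm(u+v)$ up to a constant, and the twist is $\pm u$ plus a function of the lengths. In both cases, therefore,
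\[
dy=J\,du\,dv\,dr,\qquad w(\rho)=w(\rho')\,\frac J{\sinh r}.
\]
So we must compare $\sum_\gamma Jf/\sinh r$ with $\hbar\int Jf\,du\,dv\,dr$. The function $Jf$ is tame, and by \eqref{type1} and \eqref{type2} it is supported in a cube of side $CR$. If $r\ge t$ on its support, with $t\ge\theta$, then Lemma \ref{mix} and \eqref{osc} bound the difference by $CR^3e^{-\eta t}\sup J$.

In type 1 we take $t=\theta$. Since $r$ is large, the first term of $\cosh\frac L2$ in \eqref{type1} dominates, and $J\le C$. In type 2 we take $t=T$. Since $\theta\le T/4$, the lengths $L_i$ are large, and \eqref{type2} gives
\[
J\le C\Big(\coth\frac{x_1}2+\coth\frac{x_2}2\Big)\le Ce^\theta .
\]
As $e^{\theta-\eta T}=e^{-\theta}$, the bound holds in both types.

Suppose finally that the pants is adjacent to an annular component of $S'$. The centraliser of its holonomy in $G$ slides the feet which lie on it, and does not change $X$. Its centraliser in $\Gamma$ slides them by multiples of $\ell_0$. We therefore restrict one foot on this annulus to an interval of length $\ell_0$ and argue as before. The integral over this foot gives the factor $\ell_0$ in $w(\rho')$.
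\end{proof}

\subsection{Comparison of the two measures}

Consider a sequence of moves $S=S_0\to S_1\to\dots\to S_k$. Let $\mathcal L$ be the multicurve formed by the boundary curves of all the $S_i$. Let $N_i(X)$ be the number of legal moves for $X_{S_i}$. Define $p(X)=\prod_{i<k}1/N_i(X)$ if all the moves of the sequence are legal, and $p(X)=0$ otherwise.

\begin{lemma}\label{tame}
Fix $X_{S_k}$, and regard $p$ as a function of the remaining lengths and twists of $\mathcal L$, each twist lying between $0$ and the length of its curve. Then $p$ belongs to a tame family which does not depend on $X_{S_k}$ or $T$.
\end{lemma}

\begin{proof}
Legality of the sequence is a tame condition on the lengths of $\mathcal L$. Assume that it holds. The multicurve $\mathcal L$ cuts $X$ into \emph{pieces}, namely the pants of the moves and the non-annular components of $X_{S_k}$.

Let $b$ be a narrow arc of $X_{S_i}$. If the next move cuts an arc, then $b$ equals that arc or is disjoint from it. The cut surface is locally convex, and its convex core is $X_{S_{i+1}}$. So $b\cap X_{S_{i+1}}$ is empty, a point, or a single segment homotopic to a narrow arc of $X_{S_{i+1}}$. By induction, $b$ crosses $\mathcal L$ at most $2k$ times.

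Between two crossings, $b$ is homotopic to a narrow arc $b'$ of a piece. A boundary point at distance $s$ from the foot of $b'$ lies at distance $\arcsinh(\sinh b'\cosh s)$ from the opposite boundary line. At the crossing points, therefore, $\cosh s\le1/\sinh b'$. By \eqref{collar}, $s$ is at most half the length of the curve crossed.

Thus $b$ is homotopic to a chain of at most $2k+1$ narrow arcs of pieces. Consecutive arcs lie on opposite sides of a curve of $\mathcal L$, and are joined by a segment which goes at most once around that curve. Conversely, every such chain in $X_{S_i}$ with ends on $\partial X_{S_i}$ is homotopic to an arc. Different chains give different arcs, as one sees in the tree of pieces of the universal cover.

There are $O(1)$ chains. The length of the arc homotopic to a chain is computed from a product of $O(1)$ matrices $M(u,v,r)$. This uses only $O(1)$ real parameters of $X_{S_k}$: its boundary lengths, and the lengths and feet of its narrow arcs. Hence the number of chains giving narrow arcs is tame. So are $N_i$ and $p$.
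\end{proof}

\begin{proposition}\label{compare}
Let $S$ have type $(g,n)$ with $\chi<0$. For every product of intervals $B\subset(0,R]^n$,
\[
\Big|\int_{\M(S)}\one(L\in B)\,d(\mu_S-\mu_S^T)\Big|\le CR^Ne^{-cT}.
\]
\end{proposition}

\begin{proof}
On small surfaces, $\mu_S^T=\mu_S$. On the set where a move $S\to S'$ is legal, $\mu_S^T=E_{S'}^S\mu_{S'}^T$ by Lemma \ref{core}. There we have
\[
\mu_S-\mu_S^T=(\mu_S-E_{S'}^S\mu_{S'})+E_{S'}^S(\mu_{S'}-\mu_{S'}^T).
\]
This holds for all surfaces, connected or not. Averaging over the legal moves and iterating, we obtain
\begin{equation}\label{tele}
\mu_S-\mu_S^T=\sum_{k\ge1}\ \sum_{S=S_0\to\dots\to S_k}p\cdot E^S_{S_{k-1}}\big(\mu_{S_{k-1}}-E_{S_k}^{S_{k-1}}\mu_{S_k}\big).
\end{equation}
The sequences form finitely many $\Mod(S)$-orbits, and we treat one orbit at a time.

Where the last move is not long, we insert the surface $S''$ of Lemma \ref{legal} and write
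\[
\mu_{S_{k-1}}-E_{S_k}^{S_{k-1}}\mu_{S_k}=\big(\mu_{S_{k-1}}-E_{S''}^{S_{k-1}}\mu_{S''}\big)+E_{S''}^{S_{k-1}}\big(\mu_{S''}-E_{S_k}^{S''}\mu_{S_k}\big).
\]
This does not change $\mathcal L$, and the cases are separated by tame conditions on $x_1,x_2$. So it suffices to bound a term of the form \eqref{tele} whose weight is tame, is at most $1$, and vanishes unless the last move is long. The factor $\one(L\in B)$ is included in the weight.

Up to finite index, the stabiliser of the sequence is an extension of $\Mod(S_k)$ by the Dehn twists about $\mathcal L$. After unfolding, the term becomes a sum over $\rho'\in\mathcal R(S_k)/\Mod(S_k)$, with bounded symmetry factors. Each summand is the difference estimated in Lemma \ref{step}, integrated over the coordinates of $S$ which are not coordinates of $S_{k-1}$. Cutting an arc $a$ increases the boundary length by at most $2a$. So all curves of $\mathcal L$ have length at most $CR$, and the domain of this integration has volume at most $CR^N$.

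By Lemmas \ref{step} and \ref{apriori}, the $\rho'$ with $\dep(\rho')\le\eta\theta$ contribute at most $CR^Ne^{-\eta\theta}$. For the other $\rho'$ we bound the two terms of the difference separately. Their extensions $\rho$ also have depth greater than $\eta\theta$. So Lemma \ref{apriori}, applied to $S_{k-1}$ and to $S_k$, bounds both terms by $CR^Ne^{-\eta\theta/2}$.
\end{proof}

\subsection{Removing the truncation}

Let $\Delta_{I,\mathbf d}=\tau_{I,\mathbf d}^{T+1}-\tau_{I,\mathbf d}^T$, in the notation of \eqref{shape}. Choose $R_T=CT$ so that all these measures are supported in $L_j\le R_T$. We claim that for every product of intervals $B$,
\begin{equation}\label{cauchy}
|\Delta_{I,\mathbf d}(B)|\le CT^Ne^{-cT}.
\end{equation}
We may assume that $B$ lies in $L_j\le R_T$, and we use descending induction on $|I|$. Evaluate $\mu^{T+1}-\mu^T$ on $B'\times B$, where $B'$ is a product of intervals in $(R_T,R_T+1]^I$. By Proposition \ref{compare}, the result is $O(T^Ne^{-cT})$. Only the sets $I'\supset I$ contribute in \eqref{shape}, and those with $I'\ne I$ are bounded by induction. So the polynomial
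\[
\sum_{\mathbf d}\Delta_{I,\mathbf d}(B)\prod_{i\in I}L_i^{2d_i}
\]
has integral $O(T^Ne^{-cT})$ over every such $B'$. Its degree is bounded. Hence its coefficients satisfy the same bound, with a larger $N$. This proves \eqref{cauchy}.

Integration by parts now gives, for $\re z_j>-\varepsilon$,
\[
\Big|\int\prod_{j\notin I}L_je^{-z_jL_j}\,d\Delta_{I,\mathbf d}\Big|\le CT^Ne^{-cT+n\varepsilon R_T}\prod_j(1+|z_j|).
\]
For small $\varepsilon$ this is summable in $T$. So each integral in \eqref{shapeW} converges locally uniformly on $\re z_j>-\varepsilon$ as $T\to\infty$. On the other hand, Proposition \ref{compare} and integration by parts show that $W^T_{g,n}\to W_{g,n}$ for $\re z_i>0$. Hence $W_{g,n}$ has an expansion of the form \eqref{shapeW}, with coefficients holomorphic in $\re z_j>-\varepsilon$. This is statement (a).

By \eqref{pgt}, $W^T_{0,2}-(z_1+z_2)^{-2}$ converges to $\phi(z_1+z_2)$ for $\re(z_1+z_2)>-\eta$. We may therefore let $T\to\infty$ in Proposition \ref{exact}, computing the residue on a fixed small circle. This gives (b), and Theorem \ref{main} is proved. \qed

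\begin{proof}[Proof of Corollary \ref{cor}]
By Lemma \ref{apriori}, we may assume that $\min\Lambda_i$ is large, and we may discard the covers with some $L_i\le\Lambda_i/2$. Choose $T$ comparable to $\min\Lambda_i$, with $R_T<\min\Lambda_i/2$. On $\prod_i(\Lambda_i/2,\Lambda_i]$, only the term of \eqref{shape} with all curves free remains. By \eqref{cauchy}, its coefficients are within $O(e^{-cT})$ of those of $\hbar^{2g-2+n}P_{g,n}$. The left side of \eqref{count} is the integral of $\prod_i\sigma(L_i)$ against $\mu_S$. So Proposition \ref{compare} and integration by parts give \eqref{count}.

For \eqref{top}, consider a subsurface $Z$ in \eqref{exp} for which all boundary curves are free. Let $e$ be the number of curves of an adapted pants decomposition which lie in $Z$ or on its boundary. By \eqref{vol}, $Z$ contributes a polynomial of degree at most $6g-6+2n-2e$. If $e=0$, then $Z$ is empty and contributes $V_{g,n}$.

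If $e=1$, then $Z$ is a single annulus, and $\int\ell\,d\nu_Z\to c_\Gamma$ as $T\to\infty$. In degree $6g-8+2n$, its orbit contributes $c_\Gamma$ times the integral of $e^{\frac12\sum L_i^2\psi_i}$ over the corresponding boundary divisor. The only divisors which do not arise are those with no marked point on one side. The integral over these vanishes, because the integrand is pulled back from the other factor. This proves \eqref{top}.
\end{proof}

\section{Examples}

\subsection{Some examples}

For pairs of pants, \eqref{rec} says that the principal part of $W_{0,3}$ at $z_0=0$ is
\[
\frac\hbar{z_0^2}\,W_{0,2}(0,z_1)\,W_{0,2}(0,z_2).
\]
For one-holed tori it gives
\[
W_{1,1}(z)=\hbar\Big(\frac1{8z^4}+\frac{\pi^2+6c_\Gamma}{12z^2}+b_\Gamma+O(z)\Big),
\]
where the constant $b_\Gamma$ belongs to the regular part. The first polynomials are
\begin{align*}
P_{0,3}&=1,\qquad P_{1,1}=\frac{L^2+4\pi^2}{48}+\frac{c_\Gamma}2,\qquad P_{0,4}=2\pi^2+\frac12\sum_iL_i^2+3c_\Gamma,\\
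P_{1,2}&=V_{1,2}(L_1,L_2)+\frac{c_\Gamma}4\big(4\pi^2+L_1^2+L_2^2\big)+\frac{c_\Gamma^2+\phi''(0)}2+b_\Gamma .
\end{align*}
The last formula shows how the regular part in one topology enters the main term in the next.

\subsection{Specialisation to closed surfaces}

Let $\Sigma$ be a closed surface and $n=1$. Since $\int_{\overline\M_{g,1}}\psi^{3g-2}=1/(24^gg!)$, the leading term of \eqref{count} is
\[
\frac1{2^{4g-2}}\cdot\frac{2\,\Lambda^{6g-4}e^{\Lambda/2}}{12^g\,g!\,(3g-2)!\,(2\pi\area\Sigma)^{2g-1}} .
\]
This agrees with the asymptotic number of geodesics bounding an immersed surface of genus $g$ found in \cite{ES}. Corollary \ref{cor} adds all the lower powers of $\Lambda$, with an error $O(e^{(1/2-c)\Lambda})$.

\subsection{Specialisation to triangulated surfaces}

Let $\Gamma=PSL_2(\mathbb Z)$, so that $\hbar=3/(2\pi^2)$. Given $H$, take the Farey triangles dual to the smallest $H$-invariant subtree, modulo $H$. This identifies $\mathcal C_{g,n}$ with the set of connected oriented surfaces of genus $g$, with $n$ numbered boundary components, which are glued from triangles in such a way that
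\begin{itemize}
\item every vertex lies on the boundary;
\item the number $k_v$ of triangle corners at each vertex $v$ is at least $2$.
\end{itemize}
The inverse construction attaches a half-plane of the Farey tessellation to each boundary edge. Successive boundary vertices, viewed as primitive vectors of $\mathbb Z^2$, satisfy $q_{v-1}+q_{v+1}=k_vq_v$. Hence $2\cosh(L_i/2)$ is the integer
\[
t_i=\operatorname{Tr}\prod_{v\in\partial_i}\begin{pmatrix}k_v&-1\\1&0\end{pmatrix},
\]
where the product is taken in cyclic order, and $\sigma(L_i)=\sqrt{t_i^2-4}$.

So $W_{g,n}$ is a generating function of triangulated surfaces, with explicit weights depending only on the vertex degrees, and its loop equations are those of the Weil--Petersson curve. For instance, the number of such tori with one boundary component of trace at most $t$, weighted by $1/\#\Aut$, is
\[
\frac t{4\pi^2}\Big(\log^2t-2\log t+2+\pi^2+6c_\Gamma\Big)+O(t^{1-c}).
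\]
The order $t\log^2t$ also occurs in Ghosh and Sarnak's average of class numbers of Markoff surfaces \cite{GS}.

\section{Other properties}

\begin{itemize}
\item Loop equations. Put $x=z^2$, $y=-\frac12\area(\Sigma)\sin2\pi z$, and
\[
\omega_{0,1}=y\,dx,\qquad\omega_{0,2}=\Big(\frac1{(z_1-z_2)^2}+\phi(z_1+z_2)\Big)dz_1dz_2,\qquad\omega_{g,n}=W_{g,n}\prod_idz_i ,
\]
the last for $2g-2+n>0$. As germs at the origin, these forms satisfy the abstract loop equations of \cite{BEO,BS}. The linear equations are the evenness in Theorem \ref{main}(a). The quadratic equations are equivalent to (b), because odd parts do not contribute to \eqref{rec}, as we saw in the proof of Proposition \ref{exact}.

\item Graph expansion. By \cite{BS}, each stable $\omega_{g,n}$ is therefore a finite sum over bipartite graphs. The vertices carry either the ordinary topological recursion invariants of $(x,y,\omega_{0,2})$ or the purely holomorphic parts of the $\omega_{h,k}$. Formula \eqref{exp} is a geometric version of this expansion.

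\item Dependence on $\Gamma$. The top homogeneous part of $P_{g,n}$ is the same for all lattices. The next one depends on $\Gamma$ only through the single number $c_\Gamma$, for all $g$ and $n$. The polynomials $P_{0,3}$, $P_{0,4}$ and $P_{1,1}$ are determined by the Selberg zeta function.
\end{itemize}

\section{Conclusion}

The prime geodesic theorem is the case $(0,2)$ of a family of counting theorems, one for each topology. We have proved that this family is governed by the same loop equations as the Weil--Petersson volumes. The area of the surface is the inverse of the expansion parameter, and its Selberg zeta function supplies the two-point function. For the modular group this gives an exact link between triangulated surfaces and the volumes of moduli spaces.

Two questions remain open. We have continued $W_{g,n}$ only slightly past the origin, whereas $W_{0,2}$ is meromorphic everywhere. We also have no closed expression for the regular parts, beginning with $b_\Gamma$. A continuation to all of $\mathbb C^n$ might express them through the eigenfunctions of the Laplacian of $\Sigma$.

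\begin{thebibliography}{99}
\bibitem{ABO} J.~E. Andersen, G. Borot, N. Orantin, Geometric recursion, arXiv:1711.04729.
\bibitem{BEO} G. Borot, B. Eynard, N. Orantin, Abstract loop equations, topological recursion and new applications, Commun. Number Theory Phys. 9 (2015).
\bibitem{BS} G. Borot, S. Shadrin, Blobbed topological recursion: properties and applications, arXiv:1502.00981.
\bibitem{BE} B. Bowditch, D. Epstein, Natural triangulations associated to a surface, Topology 27 (1988).
\bibitem{Bo1} L. Bowen, Immersions of pants into a fixed hyperbolic surface, arXiv:math/0505480.
\bibitem{Bo2} L. Bowen, A generalization of the prime geodesic theorem to counting conjugacy classes of free subgroups, arXiv:math/0606162.
\bibitem{Bu} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.
\bibitem{CCN} R. Chakraborty, I. Choi, B. Nag, Counting elements and conjugacy classes of fixed genus in hyperbolic groups, arXiv:2611.25330.
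\bibitem{EP} D. Epstein, R. Penner, Euclidean decompositions of noncompact hyperbolic manifolds, J. Differential Geom. 27 (1988).
\bibitem{ES} V. Erlandsson, J. Souto, Counting geodesics of given commutator length, arXiv:2304.10274.
\bibitem{Ey} B. Eynard, Recursion between Mumford volumes of moduli spaces, arXiv:0706.4403.
\bibitem{EO} B. Eynard, N. Orantin, Weil--Petersson volume of moduli spaces, Mirzakhani's recursion and matrix models, arXiv:0705.3600.
\bibitem{GS} A. Ghosh, P. Sarnak, Integral points on Markoff type cubic surfaces, Invent. Math. 229 (2022).
\bibitem{Iw} H. Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Amer. Math. Soc., 2002.
\bibitem{KM} J. Kahn, V. Markovi\'c, The good pants homology and the Ehrenpreis conjecture, Ann. of Math. 182 (2015).
\bibitem{Mi1} M. Mirzakhani, Simple geodesics and Weil--Petersson volumes of moduli spaces of bordered Riemann surfaces, Invent. Math. 167 (2007).
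\bibitem{Mi2} M. Mirzakhani, Weil--Petersson volumes and intersection theory on the moduli space of curves, J. Amer. Math. Soc. 20 (2007).
\bibitem{Pa} P.~S. Park, Conjugacy growth of commutators, arXiv:1802.09507.
\bibitem{Ra} M. Ratner, The rate of mixing for geodesic and horocycle flows, Ergodic Theory Dynam. Systems 7 (1987).
\bibitem{Wi} A. Wilkie, Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function, J. Amer. Math. Soc. 9 (1996).
\bibitem{Wo} S. Wolpert, On the Weil--Petersson geometry of the moduli space of curves, Amer. J. Math. 107 (1985).
\bibitem{YC} Y. Yomdin, G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.
\end{thebibliography}

\end{document}
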